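\documentclass[11pt, leqno, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand*{\bydef}{\overset{\rm def}{=}}
\newcommand*{\norm}[1]{\Vert #1\Vert}
\renewcommand*{\div}{\operatorname{div}}
\renewcommand*{\Re}{\operatorname{Re}}
\newcommand*{\id}{\operatorname{Id}}
\newcommand*{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Axisymmetric Navier--Stokes--Maxwell]{Global Leray solutions to the three-dimensional axisymmetric Navier--Stokes--Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A viscous incompressible plasma obeys the Navier--Stokes equations, coupled to Maxwell's equations by the Lorentz force and Ohm's law. In three dimensions, global solutions of this system have only been constructed when the electromagnetic field is small or the speed of light is large.

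In this paper, we prove that every axisymmetric initial datum of finite energy generates a global weak solution satisfying the energy inequality. The three fields may have swirl, they are only assumed to be square integrable, and there is no condition on their size or on the physical parameters. We also show that axisymmetric solutions are weakly stable when their initial electromagnetic fields converge strongly.

The proof transfers the logarithmic velocity estimate of the planar theory to light rays. The rays on which it fails form a set of small capacity, and such a set is shown to carry only a small part of the Lorentz force.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A viscous incompressible plasma with velocity $u=u(t,x)$, pressure $p=p(t,x)$ and electromagnetic field $(E,B)=(E,B)(t,x)$ is modeled by the Navier--Stokes--Maxwell equations
\begin{subequations}\label{NSM}
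\begin{equation}
\begin{cases}
\begin{aligned}
\text{\tiny(Navier--Stokes)}&&&\partial_t u+u\cdot\nabla u-\nu\Delta u+\nabla p=j\times B,&\div u=0,\\
\text{\tiny(Amp\`ere)}&&&\tfrac1c\partial_tE-\nabla\times B=-j,\\
\text{\tiny(Faraday)}&&&\tfrac1c\partial_tB+\nabla\times E=0,&\div B=0.
\end{aligned}
\end{cases}
\end{equation}
Here $(t,x)\in\R^+\times\R^3$, while $\nu>0$ is the viscosity and $c>0$ is the speed of light. We prescribe
\begin{equation}
(u,E,B)|_{t=0}=(u_0,E_0,B_0).
\end{equation}
The current $j$ is determined, for a conductivity $\sigma>0$, by one of the two laws
\begin{align}
\text{\tiny(Ohm's law)}&\qquad j=\sigma(cE+u\times B),\label{Ohm1}\\
\text{\tiny(Solenoidal Ohm's law)}&\qquad j=\sigma\big(cE+\mathbb P(u\times B)\big),\quad \div E=0,\label{Ohm2}
\end{align}
\end{subequations}
where $\mathbb P$ is Leray's projector. Our results hold for both.

\subsection{Review of earlier results}

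The basic a priori bound for \eqref{NSM} is the energy inequality
\begin{equation}\label{energy}
\norm{(u,E,B)(t)}_{L^2}^2+2\int_0^t\Big(\nu\norm{\nabla u}_{L^2}^2+\frac1\sigma\norm{j}_{L^2}^2\Big)d\tau\le\norm{(u_0,E_0,B_0)}_{L^2}^2 .
\end{equation}
When $E=B=0$, Leray \cite{Leray} showed that it suffices for the construction of global weak solutions. His argument breaks down for \eqref{NSM}. Maxwell's equations have no smoothing effect, so both factors of $j\times B$ converge only weakly along a sequence of approximate solutions. Whether Leray's theorem nevertheless holds for \eqref{NSM} is a central open problem in the subject; see \cite{a19,ag20} and the recent discussion in \cite{HIS}.

In two dimensions, Masmoudi \cite{Masmoudi} obtained global solutions for large data by assuming that $(E_0,B_0)\in H^s$, with $s>0$. The velocity is then bounded in terms of the energy and of the logarithm of a Sobolev norm of the electromagnetic field, and this dependence is weak enough to close a Gr\"onwall argument. Ars\'enio and Gallagher \cite{ag20} sharpened the estimate and made it uniform in $c$. Ars\'enio, Houamed and Said-Houari \cite{ahs} extended it to fluids with a rough density, by isolating the part of the velocity driven by the Lorentz force and using that this part has finite energy. See also \cite{MZ} for planar data in a space close to $L^2$. Recently, Yu constructed finite-energy solutions of a one-dimensional compressible model \cite{Yu1}, and studied defects of the Lorentz force when the velocity is prescribed \cite{Yu2}.

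Much less is known in three dimensions. Small data in critical spaces are treated in \cite{IK,GIM}. In \cite{ag20}, global weak solutions are built for finite-energy data whose electromagnetic part is small in $\dot H^s$, for some $s\in[\frac12,\frac32)$. The work closest to ours is that of Ars\'enio, Hassainia and Houamed \cite{ahh}. They prove global well-posedness for sufficiently regular axisymmetric data such that $u_0$ and $E_0$ have no swirl and $B_0$ is purely azimuthal, provided that $c$ exceeds a threshold depending on the data. For a given value of $c$, we know of no global existence theorem for large axisymmetric data, even if they are smooth and compactly supported.

\subsection{Objectives and main results}

We settle the existence problem in the axisymmetric class. Let $R_\vartheta$ be the rotation of angle $\vartheta$ about the $x_3$-axis. A vector field $w$ is \emph{axisymmetric} if $w(R_\vartheta x)=R_\vartheta w(x)$ for all $\vartheta$. None of its cylindrical components is required to vanish.

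By a \emph{weak solution} of \eqref{NSM}, we mean a triple with
\[
u\in L^\infty(\R^+;L^2)\cap L^2(\R^+;\dot H^1),\qquad (E,B)\in (C\cap L^\infty)(\R^+;L^2),\qquad j\in L^2(\R^+;L^2),
\]
such that $u$ is weakly continuous in $L^2$, the initial data are attained, and the equations hold in the sense of distributions. The momentum equation is tested against divergence-free fields. A \emph{Leray solution} is a weak solution satisfying \eqref{energy} for every $t\ge0$.

\begin{theorem}\label{thm:existence}
Let $\nu,\sigma,c>0$ and consider either of the laws \eqref{Ohm1} and \eqref{Ohm2}. Let
\[
(u_0,E_0,B_0)\in L^2(\R^3)
\]
be axisymmetric, with $\div u_0=\div B_0=0$, and with $\div E_0=0$ in the case of \eqref{Ohm2}. Then \eqref{NSM} has a global axisymmetric Leray solution.
\end{theorem}

\begin{remark}
As far as existence is concerned, this removes from \cite{ahh} the condition on $c$, the conditions on the swirl and the regularity of the data. For axisymmetric data, it also removes the smallness and the regularity required in \cite{ag20}.
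\end{remark}

\begin{remark}
We do not prove uniqueness or regularity. We do not solve the existence problem for data without symmetry either, since axisymmetry is used in each of the three steps described below.
\end{remark}

The same proof gives the weak stability of the system.

\begin{theorem}\label{thm:stability}
Let $(u_n,E_n,B_n)$ be axisymmetric Leray solutions of \eqref{NSM}. Assume that the initial velocities converge weakly in $L^2$ and that the initial electromagnetic fields converge strongly in $L^2$. Then a subsequence converges, weakly in $L^2$ at every time, to a weak solution $(u,E,B)$, and
\[
j_n\times B_n\to j\times B\quad\text{in}\quad \mathcal D'\big((0,\infty)\times\R^3\big).
\]
\end{theorem}

The estimates are established in Sections \ref{sec:apriori} to \ref{sec:log}, and both theorems are proved in Section \ref{sec:proof}.

\subsection{Difficulties and strategy of proof}

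Our starting point is the key estimate of \cite{ahs}, which descends from \cite{Masmoudi,ag20}. In the plane, the dissipation controls $u$ in $L^2_tL^\infty_x$ up to the square root of a logarithm, and a loss of that size in the exponent of Gr\"onwall's lemma is absorbed by any gain of a power. In \cite{ahs}, the power comes from the $H^s$ regularity of the data.

There are two obstacles here. First, the data have no regularity. Second, the planar estimate degenerates like $r^{-1/2}$ at distance $r$ from the axis. One cannot simply work away from the axis, because electromagnetic waves cross it, and oscillations created there are radiated into the whole space.

\subsubsection*{Gr\"onwall's lemma along light rays}
We split the high frequencies of $(E,B)$ into packets which follow light rays $\gamma$. Up to small errors, the energy of a packet grows at most at the rate $|u(t,\gamma(t))|$. We use this only while $r\ge\delta$. The rays which concern us spend a time $O(\delta)$ in the region $r<\delta$, so the Joule dissipation in \eqref{energy} limits the total energy gained there to $O(\delta^{1/2})$. This is our gain of a power.

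\subsubsection*{The logarithmic estimate}
We show that the integral of $|u|$ along the remaining part of a ray is $O(\log^{1/2}\frac1\delta)$, on average over any family of rays which is not too concentrated. Hence, the rays along which energy may be amplified by more than $\delta^{-1/4}$ fill a set of capacity $O(1/\log\frac1\delta)$. Outside this set, the high frequencies of $B$ are small.

\subsubsection*{The Lorentz force on exceptional rays}
We have no compactness on the exceptional set. We use instead the second observation of \cite{ahs}, that the flow driven by $j\times B$ has finite dissipation. We deduce from it that $j\times B$, including its gradient part, is bounded in $H^{-1}$ of space-time away from the axis. Its net contribution on a set of small capacity is therefore small.

\medskip
Several other tools are borrowed. Proposition \ref{prop:force} is a parabolic version of an inequality of Bourgain and Brezis \cite{BB}, and adapts Maz'ya's proof of it \cite{Mazya}. Wave packets go back to \cite{CF}, and our use of transversality is in the spirit of \cite{KRT}. Section \ref{sec:log} uses the energy method of Kaufman \cite{Kaufman} for projections. The passage to the limit is a concentration-cancellation argument in the sense of \cite{DM}; see \cite{JZ,KW} for the removal of an axis of symmetry in other models.

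\subsection{Notation}

We write $r(x)=(x_1^2+x_2^2)^{1/2}$, $z(x)=x_3$, and denote the cylindrical frame by $(e_r,e_\theta,e_z)$. Functions of $(r,z)$ are identified with rotation-invariant functions of $x$. We set
\[
d(x,x')\bydef\big|\big(r(x)-r(x'),z(x)-z(x')\big)\big|\le|x-x'|,\qquad \mathcal T(x,s)\bydef\{x':d(x,x')<s\}.
\]

The operator $S_h$ is the convolution with $h^{-3}\varphi(\cdot/h)$, where $\varphi\ge0$ is smooth, radial, of integral one and supported in the unit ball. We write $D=-i\nabla$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. We fix a smooth radial function $\mathfrak p$ with values in $[0,1]$, equal to $1$ for $|\xi|\le\frac12$ and to $0$ for $|\xi|\ge1$, and we put
\[
P_{<N}\bydef\mathfrak p(D/N),\qquad P_N\bydef P_{<2N}-P_{<N},\qquad P_{\ge N}\bydef\id-P_{<N}.
\]
If a multiplier $\Pi$ has the kernel $k$, then
\begin{equation}\label{commutator}
\norm{[\Pi,a]}_{L^2\to L^2}\le\norm{\nabla a}_{L^\infty}\norm{|x|k}_{L^1}.
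\end{equation}
Finally, $L^p_TX=L^p(0,T;X)$, and $A\lesssim A'$ means $A\le CA'$. The dependence of $C$ is specified in Section \ref{sec:scheme}.

\section{Approximation scheme and a priori estimates}\label{sec:apriori}

Multiplying $x$ by $\sigma c$ and $t$ by $\sigma c^2$, and dividing $(u,E,B)$ by $c$, reduces \eqref{NSM} to the case $c=\sigma=1$, with viscosity $\nu\sigma$. We therefore assume that $c=\sigma=1$.

\subsection{The regularized system}\label{sec:scheme}

Let $\mathbb Q=\id$ for \eqref{Ohm1} and $\mathbb Q=\mathbb P$ for \eqref{Ohm2}. Given $\epsilon\in[0,1]$, set $\Lambda\bydef e^{\epsilon\Delta}$ and consider
\begin{equation}\label{approx}
\begin{cases}
\partial_tu+(\Lambda u)\cdot\nabla u-\nu\Delta u+\nabla p=j\times B,\qquad \div u=0,\\
\partial_tE-\nabla\times B=-\Lambda j,\qquad \partial_tB+\nabla\times E=0,\qquad\div B=0,\\
j=E+\mathbb Q(u\times B),\qquad \mathbb QE=E.
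\end{cases}
\end{equation}
The case $\epsilon=0$ is \eqref{NSM}.

For $\epsilon>0$, we seek $(E,B)=\Lambda^{1/2}(E',B')$, where $(E',B')$ solves Maxwell's equations with current $\Lambda^{1/2}j$ and initial value $(E_0,B_0)$. Since $\Lambda^{1/2}$ maps $L^2$ to $L^\infty$, the quantities $j$, $j\times B$ and $\Lambda u\otimes u$ are Lipschitz functions of $(u,E',B')$ from bounded sets of $L^2$ into $L^2$. The contraction principle gives a unique local mild solution, which is axisymmetric by uniqueness. As $(j\times B)\cdot u=-j\cdot(u\times B)$ and $\mathbb Qj=j$, it satisfies
\[
\frac12\frac d{dt}\norm{(u,E',B')}_{L^2}^2+\nu\norm{\nabla u}_{L^2}^2+\norm j_{L^2}^2=0.
\]
Hence it is global, and $(u,E,B)$ obeys \eqref{energy}.

\emph{From now on, $(u,E,B)$ is any axisymmetric weak solution of \eqref{approx}, for some $\epsilon\in[0,1]$, for which the left-hand side of \eqref{energy} never exceeds a number $\mathcal E$.} We fix $T>0$ and a compact rotation-invariant set
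\[
K\subset(0,T)\times\{r>0\}.
\]
The constants in $\lesssim$ depend only on $\nu$, $\mathcal E$, $T$ and $K$. We also introduce a parameter
\[
0<\delta\le\min\big\{\tfrac1{16},\min\nolimits_Kr\big\},
\]
and write $\lesssim_\delta$ when a constant may depend on it as well. Setting $g(t)\bydef1+\norm{u(t)}_{H^1}$, the energy bound and the embedding $L^1\subset H^{-2}$ give
\begin{equation}\label{basic}
\norm g_{L^2(0,T)}+\norm{j\times B}_{L^2_TL^1}+\norm{\partial_tu}_{L^2_TH^{-3}}\lesssim1.
\end{equation}

\subsection{Logarithmic bounds on the velocity field}

Let $\zeta_\delta=\zeta(r/\delta)$, where $\zeta$ is smooth, vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. We set $\tilde u\bydef\zeta_\delta u$, so that $\norm{\tilde u}_{H^1}\lesssim_\delta g$.

\begin{lemma}\label{lemma:log}
If $0<h\le\rho\le\delta/8$, then $S_h\tilde u$ is supported in $\{r\ge\delta/8\}$ and, for almost every $t$,
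\begin{gather}
|S_h\tilde u(x)-S_\rho\tilde u(x)|\lesssim_\delta\log\tfrac1h\,\norm{\nabla\tilde u}_{L^2(\mathcal T(x,\rho))},\label{log1}\\
\norm{S_h\tilde u}_{L^\infty}\lesssim_\delta g\log\tfrac1h,\qquad \norm{\nabla S_h\tilde u}_{L^\infty}\lesssim_\delta g/h.\label{log2}
\end{gather}
\end{lemma}

\begin{proof}
Let $r(x)\ge\delta/8$ and $0<s\le1$. The set $\mathcal T(x,s)$ contains $\gtrsim_\delta1/s$ disjoint rotated copies of the ball $\{|x'-x|<s\}$, and $|\nabla\tilde u|$ is rotation-invariant. Therefore
\[
s|\partial_sS_s\tilde u(x)|+s|\nabla S_s\tilde u(x)|\lesssim s^{-\frac12}\norm{\nabla\tilde u}_{L^2(|x'-x|<s)}\lesssim_\delta\norm{\nabla\tilde u}_{L^2(\mathcal T(x,s))}.
\]
We conclude by integrating against $ds/s$ and using $\norm{S_1\tilde u}_{L^\infty}\lesssim1$.
\end{proof}

\subsection{Control of the Lorentz force in a negative Sobolev space}

The test field in the next statement need not be divergence free. This will allow us to localize the force with arbitrary cutoffs.

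\begin{proposition}\label{prop:force}
Let $\Phi$ be a smooth axisymmetric field supported in $K$. Then, for every function $\chi=\chi(t,r,z)$ in $C_c^\infty(\R^3)$,
\[
\Big|\iint\chi\,(j\times B)\cdot\Phi\,dxdt\Big|\lesssim\norm\Phi_{C^1}\norm{\nabla_{t,r,z}\chi}_{L^2(dt\,dr\,dz)}.
\]
\end{proposition}

\begin{proof}
Set $f\bydef j\times B$ and regard its cylindrical components as functions of $(t,y)$, where $y=(r,z)$. Fix a cutoff $0\le\alpha(t,y)\le1$, compactly supported in $(0,T)\times\{r>0\}$ and equal to $1$ on $K$. On its support, $dx=2\pi r\,dy$ is comparable to $dy$. As $\norm\chi_{L^6}\lesssim\norm{\nabla_{t,y}\chi}_{L^2}$, it suffices to bound $\alpha f_\theta$ and $F\bydef\alpha(f_r,f_z)$ in $H^{-1}(\R^3_{t,y})$.

\subsubsection*{The solenoidal part}
Ladyzhenskaya's inequality in the variable $y$ bounds $|u|$ and $|\Lambda u|$ in $L^4(\supp\alpha)$. Thus, the momentum equation gives
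\[
\Big|\iint(f\cdot X+u\cdot\partial_tX)\,dxdt\Big|\lesssim\norm{\nabla X}_{L^2_{t,x}}
\]
for smooth divergence-free fields $X$ supported in $\supp\alpha$. Let $\phi(t,y)$ be a Schwartz function. The choice $X=r^{-1}\alpha\phi\,e_\theta$ bounds $\alpha f_\theta$ in $H^{-1}$.

Next, take $X=\nabla\times(r^{-1}\alpha\phi\,e_\theta)$, whose $(r,z)$ components are $r^{-1}\nabla_y^\perp(\alpha\phi)$. We move $\nabla_y^\perp$ onto $u$ in the term $u\cdot\partial_tX$, and estimate the term $\phi\,(f_r,f_z)\cdot\nabla_y^\perp\alpha$ by \eqref{basic} and $H^2(\R^2)\subset L^\infty$. This yields
\[
\Big|\iint F\cdot\nabla_y^\perp\phi\,dydt\Big|\lesssim\norm{\partial_t\phi}_{L^2_{t,y}}+\norm\phi_{L^2_tH^2_y}.
\]
In terms of the Fourier variables $(\tau,\xi)\in\R\times\R^2$, this means that
\begin{equation}\label{curl}
\iint\frac{|\xi^\perp\cdot\widehat F|^2}{\tau^2+\langle\xi\rangle^4}\,d\tau d\xi\lesssim1.
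\end{equation}

\subsubsection*{The gradient part}
We use the identity
\begin{equation}\label{identity}
|\xi|^2|\widehat F|^2=2|\xi^\perp\cdot\widehat F|^2+(2\xi\otimes\xi-|\xi|^2\id)\widehat F\cdot\overline{\widehat F}.
\end{equation}
For $s_0>0$, the integrable symbol $e^{-s_0\langle\xi\rangle^2}(2\xi\otimes\xi-|\xi|^2\id)/(\tau^2+\langle\xi\rangle^4)$ has the kernel
\[
\mathcal G(t,y)=-\frac12\int_{|t|+s_0}^\infty e^{-s}\,\frac{2y\otimes y-|y|^2\id}{4s^2}\,\frac{e^{-|y|^2/4s}}{4\pi s}\,ds.
\]
Hence, uniformly in $s_0$,
\[
|\mathcal G(t,y)|\lesssim\mathcal G_0(t,y)\bydef\frac{|y|^2}{(|t|+|y|^2)^2}.
\]
Since $|F|\le\alpha|j||B|$ and $\mathcal G_0$ is even, the Cauchy--Schwarz inequality gives
\begin{equation}\label{quadratic}
\Big|\iint F\cdot(\mathcal G*F)\,dydt\Big|\lesssim\iint\alpha|j|^2\;\mathcal G_0*(\alpha|B|^2)\,dydt.
\end{equation}

We claim that $\mathcal G_0*(\alpha|B|^2)\lesssim1$ at every $(t,y)\in\supp\alpha$. Let $A_k\subset\R^3$ be the set of points whose coordinates $y'=(r',z')$ satisfy $2^{-k}\le|y'-y|<2^{1-k}$, and let $A_k'=A_{k-1}\cup A_k\cup A_{k+1}$. Only the indices $k\ge-C$ matter. The free Maxwell group is unitary and propagates at speed one. Thus, for $|t'-t|\le2^{-k-1}$,
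\[
\norm{B(t')}_{L^2(A_k)}\le\norm{(E,B)(t)}_{L^2(A_k')}+2^{-k/2}\norm j_{L^2_TL^2}.
\]
On $A_k$, the kernel is $\lesssim4^{-k}(|t-t'|+4^{-k})^{-2}$. This function of $t'$ has integral $2$, and its integral over $|t'-t|>2^{-k-1}$ is $\lesssim2^{-k}$. Therefore
\[
\mathcal G_0*(\alpha|B|^2)(t,y)\lesssim\sum_{k\ge-C}\Big(\norm{(E,B)(t)}_{L^2(A_k')}^2+2^{-k}\Big)\lesssim1,
\]
as claimed.

Combining \eqref{curl}, \eqref{identity} and \eqref{quadratic}, and letting $s_0\to0$, we obtain
\[
\iint\frac{|\xi|^2|\widehat F|^2}{\tau^2+\langle\xi\rangle^4}\,d\tau d\xi\lesssim1.
\]
For $|\xi|\ge1$, the weight is at least $(\tau^2+4|\xi|^2)^{-1}$. The integral of $|\widehat F|^2$ over $|\xi|\le1$ is $\lesssim\norm F_{L^2_tL^1_y}^2\lesssim1$. Hence $F$ is bounded in $H^{-1}$.
\end{proof}

\section{Propagation of electromagnetic energy along light rays}\label{sec:rays}

We introduce the complex axisymmetric field and the multiplier
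\[
\psi\bydef B-i|D|^{-1}\nabla\times E,\qquad \mathcal M\bydef i\Lambda|D|^{-1}\nabla\times{}.
\]
Then $B=\frac12(\psi+\bar\psi)$. As $\mathcal M\mathbb Q=\mathcal M$, both versions of Ohm's law lead to
\begin{equation}\label{halfwave}
(\partial_t+i|D|)\psi=\mathcal Mj=-\tfrac12\Lambda(\psi-\bar\psi)+\mathcal M(u\times B).
\end{equation}
The symbols $\Lambda_\xi\ge0$ and $\mathcal M_\xi$ of $\Lambda$ and $\mathcal M$ have norm at most one. Their derivatives of order $k$ are $O(|\xi|^{-k})$, uniformly in $\epsilon$. By Duhamel's formula and Lemma \ref{lemma:strichartz} from the appendix,
\begin{equation}\label{strichartzB}
\norm{\sqrt r\,P_{<N}B}_{L^4_TL^\infty}\lesssim N^{\frac34}.
\end{equation}

\subsection{Decomposition into packets}

To a dyadic number $N$, we attach the scales
\[
\rho\bydef N^{-\frac1{160}},\qquad\eta\bydef\rho^2,\qquad h\bydef\rho^{150}.
\]
\emph{We only consider those $N$ for which $\rho\le\delta^2$.} Let $\beta\in C_c^\infty(\{|x|<2\})$ be real and even, with $\sum_{l\in\Z^3}\beta^2(\cdot-l)=1$. For each of the $O(\rho^{-6})$ points $\xi\in\eta N\Z^3$ with $N/4\le|\xi|\le4N$, set
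\[
\Pi_\xi\bydef\beta\Big(\frac{D-\xi}{\eta N}\Big),\qquad G_\xi\bydef\Pi_\xi P_N\psi,\qquad J_\xi\bydef\Pi_\xi P_N\mathcal Mj,\qquad\omega\bydef\frac\xi{|\xi|}.
\]
The dependence on $N$ is left implicit. Observe that
\[
(\partial_t+i|D|)G_\xi=J_\xi,\qquad P_N\psi=\sum_\xi\Pi_\xi G_\xi,\qquad\Pi_\xi P_N\bar\psi=\overline{G_{-\xi}}.
\]

A \emph{packet} is a triple $\gamma=(N,\xi,y)$ with $y\in\rho\Z^3$. Its ray, its cutoff and its energy are
\[
\gamma(t)\bydef y+t\omega,\qquad\phi_\gamma(t,x)\bydef\beta\Big(\frac{x-\gamma(t)}\rho\Big),\qquad m_\gamma(t)\bydef\norm{\phi_\gamma G_\xi(t)}_{L^2}^2.
\]
We write $m_\gamma^*=\sup_{[0,T]}m_\gamma$, $r_\gamma(t)=r(\gamma(t))$ and $z_\gamma(t)=z(\gamma(t))$. Note that $\sum_y\phi_\gamma^2=1$.

Let $\Gamma_N$ be the set of packets of frequency $N$ such that $|x-\gamma(t)|\le2\rho$ for some $(t,x)\in K$. There are $O(\rho^{-9})$ of them and, for $t\in[0,T]$, their cutoffs are supported in a fixed ball $\mathcal B$. They satisfy
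\begin{equation}\label{crossing}
\big|\{t\in[0,T]:r_\gamma(t)\le s\}\big|\lesssim s,\qquad s>0.
\end{equation}
Indeed, let $r_0=\min_Kr$. Then $r_\gamma\ge r_0/2$ at some time. If $r_\gamma\le r_0/4$ at another time, the horizontal speed of the ray is at least $r_0/(4T)$. This proves \eqref{crossing} for $s\le r_0/4$, and the other case is trivial.

Our first estimate uses only the bound on $j$.

\begin{lemma}[Transport of energy]\label{lemma:transport}
One has
\begin{equation}\label{ode}
m_\gamma'=2\Re\int\phi_\gamma^2J_\xi\cdot\overline{G_\xi}\,dx+q_\gamma,\qquad\text{with}\qquad\sum_y|q_\gamma(t)|\lesssim\rho\norm{G_\xi(t)}_{L^2}^2.
\end{equation}
Moreover, summing over all packets of all frequencies,
\begin{equation}\label{summable}
\sum_\gamma\Big(m_\gamma^*+\norm{\phi_\gamma J_\xi}_{L^2_TL^2}^2\Big)\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak q(\xi')$ be the product of $|\xi'|-\omega\cdot\xi'$ with a real cutoff at scale $\eta N$, equal to $1$ for $|\xi'-\xi|\le2\eta N$. The first factor vanishes to second order at $\xi$. Hence the derivatives of order $k$ of $\mathfrak q$ are $O(\eta^2N(\eta N)^{-k})$, and its kernel satisfies $\norm{|x|\check{\mathfrak q}}_{L^1}\lesssim\eta$.

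Since $(\partial_t+\omega\cdot\nabla)\phi_\gamma=0$, the identity in \eqref{ode} holds with
\[
|q_\gamma|=\Big|\int[\mathfrak q(D),\phi_\gamma^2]G_\xi\cdot\overline{G_\xi}\,dx\Big|\le\iint|\phi_\gamma^2(x)-\phi_\gamma^2(x')||\check{\mathfrak q}(x-x')||G_\xi(x)||G_\xi(x')|\,dxdx'.
\]
As $\sum_y|\phi_\gamma^2(x)-\phi_\gamma^2(x')|\lesssim|x-x'|/\rho$ and $\eta/\rho=\rho$, the bound on $q_\gamma$ follows. Integrating \eqref{ode} and using Young's inequality, we find
\[
m_\gamma^*\lesssim m_\gamma(0)+\norm{\phi_\gamma J_\xi}_{L^2_TL^2}^2+\norm{q_\gamma}_{L^1(0,T)}.
\]
Then \eqref{summable} follows from Plancherel's theorem.
\end{proof}

\subsection{Ohm's law on a packet}

Set $a\bydef S_h\tilde u$ and $a_0\bydef S_\rho\tilde u$. The growth rate of a packet is defined by
\begin{equation}\label{rate}
b_\gamma(t)\bydef\mathbf 1_{\{r_\gamma(t)\ge\delta\}}\sup_{|x-\gamma(t)|\le2\rho}|S_hu(t,x)|.
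\end{equation}
Ohm's law also couples waves which travel in opposite directions, through the terms
\[
Q_\gamma\bydef\int\phi_\gamma^2\Big(\Lambda_\xi\overline{G_{-\xi}}+\mathcal M_\xi\big(a_0\times\overline{G_{-\xi}}\big)\Big)\cdot\overline{G_\xi}\,dx,\qquad
W_\gamma\bydef\int\phi_\gamma^2|a-a_0||G_\xi||G_{-\xi}|\,dx.
\]

\begin{lemma}\label{lemma:ohm}
There are functions $Z_\gamma(t)\ge0$, with $\sum_{\gamma\in\Gamma_N}\norm{Z_\gamma}_{L^1(0,T)}\lesssim_\delta\rho$, such that
\[
2\Re\int\phi_\gamma^2J_\xi\cdot\overline{G_\xi}\,dx\le b_\gamma m_\gamma+\Re Q_\gamma+W_\gamma+Z_\gamma\qquad\text{whenever } r_\gamma(t)\ge\delta.
\]
\end{lemma}

\begin{proof}
Write $u=a+v+(u-\tilde u)$, where $v\bydef\tilde u-a$. By \eqref{halfwave},
\[
J_\xi=-\tfrac12\Lambda_\xi\big(G_\xi-\overline{G_{-\xi}}\big)+\tfrac12\mathcal M_\xi\big(a\times(G_\xi+\overline{G_{-\xi}})\big)+\sum_{i=1}^4\mathcal I^i_\xi,
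\]
where
\begin{align*}
\mathcal I^1_\xi&\bydef-\tfrac12(\Lambda-\Lambda_\xi)\big(G_\xi-\overline{G_{-\xi}}\big)+(\mathcal M-\mathcal M_\xi)\Pi_\xi P_N(a\times B),\\
\mathcal I^2_\xi&\bydef\mathcal M_\xi\big(\Pi_\xi P_N(a\times B)-a\times\Pi_\xi P_NB\big),\\
\mathcal I^3_\xi&\bydef\mathcal M\Pi_\xi P_N(v\times B),\qquad\qquad\mathcal I^4_\xi\bydef\mathcal M\Pi_\xi P_N\big((u-\tilde u)\times B\big).
\end{align*}
If $r_\gamma(t)\ge\delta$, then $a=S_hu$ on the support of $\phi_\gamma(t)$. Thus, the two main terms contribute at most $b_\gamma m_\gamma+\Re Q_\gamma+W_\gamma$, and we may take
\[
Z_\gamma\bydef2\,\mathbf 1_{\{r_\gamma\ge\delta\}}\sum_{i=1}^4\int\phi_\gamma^2|\mathcal I_\xi^i||G_\xi|\,dx.
\]
For $i\le3$, it suffices to show that $\mathcal I^i\bydef(\sum_\xi\norm{\mathcal I_\xi^i}_{L^2}^2)^{1/2}$ is $\lesssim_\delta\rho$ in $L^1(0,T)$.

\subsubsection*{Estimates of $\mathcal I^1$ and $\mathcal I^2$}
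The symbols of $\Lambda$ and $\mathcal M$ vary by $O(\eta)$ on the support of the symbol of $\Pi_\xi$. Hence \eqref{log2} gives $\mathcal I^1\lesssim_\delta\eta g\log N$. By \eqref{commutator} and \eqref{log2},
\[
\norm{\mathcal I^2_\xi}_{L^2}\lesssim_\delta\frac g{h\eta N}=\rho^8g,\qquad\text{so that}\qquad\mathcal I^2\lesssim_\delta\rho^5g.
\]

\subsubsection*{Estimate of $\mathcal I^3$}
We have $\mathcal I^3\le\norm{P_N(v\times B)}_{L^2}$. The field $v$ is supported in $\{r\ge\delta/8\}$, with $\norm v_{L^2}\lesssim_\delta hg$ and $\norm{\nabla v}_{L^2}\lesssim_\delta g$. Let $N'\bydef\rho^{-180}$. By \eqref{strichartzB},
\[
\norm{v\times P_{<N'}B}_{L^1_TL^2}\lesssim_\delta h(N')^{\frac34}=\rho^{15}.
\]
The field $P_N(v\times P_{\ge N'}B)$ is axisymmetric, so its norm is computed by testing against axisymmetric fields $w$ with $\norm w_{L^2}=1$. Applying \eqref{bernstein} to $P_Nw$ and $\nabla P_Nw$, we get
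\[
\Big|\int P_{\ge N'}B\cdot(P_Nw\times v)\,dx\Big|\lesssim\frac{\norm{\nabla(P_Nw\times v)}_{L^2}}{N'}\lesssim_\delta\frac{N+N^2h}{N'}\,g\lesssim\rho^{10}g.
\]

\subsubsection*{Estimate of $\mathcal I^4_\xi$}
If $r_\gamma(t)\ge\delta$, the supports of $\phi_\gamma(t)$ and $u-\tilde u$ are at distance at least $\delta/4$. The kernel of $\mathcal M\Pi_\xi P_N$ is $\lesssim(\eta N)^{-1}|x|^{-4}$, and $\norm{(u-\tilde u)\times B}_{L^1}\lesssim1$. So $|\mathcal I_\xi^4|\lesssim_\delta\rho^{158}$ on the support of $\phi_\gamma(t)$, which can be summed over the $O(\rho^{-9})$ packets.
\end{proof}

\subsection{Interaction of opposite waves}

The term $Q_\gamma$ oscillates rapidly in time. The term $W_\gamma$ is small because $a-a_0$ is large only on a few thin rings, and two opposite waves cannot both remain in such a ring.

\begin{lemma}\label{lemma:opposite}
With the supremum taken over all intervals $I\subset[0,T]$, one has
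\[
\sum_{\gamma\in\Gamma_N}\bigg(\sup_I\Big|\int_IQ_\gamma\,dt\Big|+\int_0^TW_\gamma\,dt\bigg)\lesssim_\delta\rho^{\frac18}.
\]
\end{lemma}

\begin{proof}
We treat the two terms separately.

\subsubsection*{Estimate of $Q_\gamma$}
Write $Q_\gamma=\int A_\gamma\overline{G_{-\xi}}\cdot\overline{G_\xi}\,dx$ with a matrix $A_\gamma(t,x)$. By \eqref{basic} and \eqref{log2},
\[
|A_\gamma|\lesssim_\delta\phi_\gamma^2\,g\log N,\qquad\norm{A_\gamma}_{L^\infty_TL^\infty}+\norm{\partial_tA_\gamma}_{L^1_TL^\infty}\lesssim_\delta\rho^{-5}.
\]
Moreover, $\partial_tG_\xi=-i|\xi|G_\xi+Y_\xi$, where $\norm{Y_\xi}_{L^2}\le2\eta N\norm{G_\xi}_{L^2}+\norm{J_\xi}_{L^2}$. Therefore
\[
2i|\xi|Q_\gamma=Q_\gamma'-\int\partial_tA_\gamma\overline{G_{-\xi}}\cdot\overline{G_\xi}\,dx-\int\Big(A_\gamma\overline{Y_{-\xi}}\cdot\overline{G_\xi}+A_\gamma\overline{G_{-\xi}}\cdot\overline{Y_\xi}\Big)dx.
\]
Integrating over $I$ and summing, we obtain
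\[
\sum_{\gamma\in\Gamma_N}\sup_I\Big|\int_IQ_\gamma\,dt\Big|\lesssim_\delta\frac{\rho^{-14}}N+\frac{\log N}N\int_0^Tg\,\big(\eta N+\norm j_{L^2}\big)\,dt\lesssim\rho.
\]

\subsubsection*{Localization near a meridian plane}
Let $\Omega\bydef x_1\partial_2-x_2\partial_1$ and $H\bydef|D|^{-1}G_\xi$. Axisymmetry means that $\Omega\psi=e_z\times\psi$. The commutator of $\Omega$ with $|D|^{-1}\Pi_\xi P_N$ is a multiplier whose symbol is $O((\eta N)^{-1})$. Hence $\norm{\Omega H}_{L^2}\lesssim(\eta N)^{-1}$. As $\norm{\partial_kH-i\omega_kG_\xi}_{L^2}\lesssim\eta\norm{G_\xi}_{L^2}$, it follows that
\[
\norm{(x_1\omega_2-x_2\omega_1)G_\xi}_{L^2(\mathcal B)}\lesssim\eta\norm{G_\xi}_{L^2}+(\eta N)^{-1}.
\]
Setting $V_\xi\bydef\{|x_1\omega_2-x_2\omega_1|\le\rho\}$, we deduce that, at every time,
\begin{equation}\label{meridian}
\sum_\xi\int_{\mathcal B\setminus V_\xi}|G_\xi||G_{-\xi}|\,dx\lesssim\rho.
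\end{equation}

\subsubsection*{Transversality}
Let $M_\xi\bydef\sum_ym^*_{(N,\xi,y)}$ and
\[
X_\xi(t)\bydef\sup_{s\in\R}\int_{|x\cdot\omega-s|\le3\rho}|G_\xi||G_{-\xi}|\,dx.
\]
If the cutoffs of $(N,\xi,y)$ and $(N,-\xi,y')$ both meet one of these slabs at time $t$, then $|(y-y')\cdot\omega+2t|\le10\rho$. By the Cauchy--Schwarz inequality,
\[
X_\xi(t)^2\le\sum_{y,y'}m^*_{(N,\xi,y)}\,m^*_{(N,-\xi,y')}\,\mathbf 1_{\{|(y-y')\cdot\omega+2t|\le10\rho\}}.
\]
Integrating in time and using \eqref{summable}, we find
\begin{equation}\label{transversal}
\sum_\xi\norm{X_\xi}_{L^2(0,T)}\lesssim\rho^{\frac12}\sum_\xi(M_\xi M_{-\xi})^{\frac12}\lesssim\rho^{\frac12}.
\end{equation}

\subsubsection*{Estimate of $W_\gamma$}
Fix $t$ and let $O\bydef\{|a-a_0|>\rho^{1/8}g\}$. Choose a maximal family of points $x^i\in O$ with $d(x^i,x^k)\ge2\rho$ for $i\ne k$. The sets $\mathcal T(x^i,\rho)$ are disjoint, so \eqref{log1} shows that there are $\lesssim_\delta\rho^{-1/4}\log^2N$ of them. The sets $\mathcal T(x^i,2\rho)$ cover $O$.

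Now, $(x_1\omega_1+x_2\omega_2)^2+(x_1\omega_2-x_2\omega_1)^2=r(x)^2r(\omega)^2$. Thus, on $V_\xi\cap\mathcal T(x^i,2\rho)$, the quantity $x\cdot\omega$ is within $3\rho$ of one of the two numbers $z(x^i)\omega_3\pm r(x^i)r(\omega)$. In other words, this set lies in two of the slabs defining $X_\xi$.

We split $\mathcal B$ into its parts outside $O$, in $O\setminus V_\xi$ and in $O\cap V_\xi$. By \eqref{log2} and \eqref{meridian},
\[
\sum_{\gamma\in\Gamma_N}W_\gamma\lesssim_\delta\rho^{\frac18}g+g\log N\Big(\rho+\rho^{-\frac14}\log^2N\sum_\xi X_\xi\Big).
\]
By \eqref{transversal}, the time integral of the right-hand side is $\lesssim\rho^{1/8}+\rho^{1/4}\log^3N\lesssim\rho^{1/8}$.
\end{proof}

\subsection{Summary}

We now combine the three lemmas. It is essential that the constant $C$ below does not depend on $\delta$.

\begin{proposition}\label{prop:gronwall}
Every $\gamma\in\Gamma_N$ satisfies
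\[
m_\gamma^*\le\big(m_\gamma(0)+\varepsilon_\gamma\big)\exp\Big(\int_0^Tb_\gamma\,dt\Big),
\]
for some numbers $\varepsilon_\gamma\ge0$ such that, for every dyadic $N_0\ge\delta^{-320}$,
\[
\sum_{N\ge N_0}\sum_{\gamma\in\Gamma_N}\varepsilon_\gamma\le C\delta^{\frac12}+C_\delta N_0^{-\frac1{1280}}.
\]
\end{proposition}

\begin{proof}
We integrate \eqref{ode} over $[0,t]$. Where $r_\gamma<\delta$, we use the Cauchy--Schwarz inequality and \eqref{crossing}. Since $r_\gamma$ is convex, the rest of $[0,t]$ consists of at most two intervals, on which we use Lemma \ref{lemma:ohm}. This gives $m_\gamma(t)\le m_\gamma(0)+\varepsilon_\gamma+\int_0^tb_\gamma m_\gamma$, with
\[
\varepsilon_\gamma\bydef C(\delta m_\gamma^*)^{\frac12}\norm{\phi_\gamma J_\xi}_{L^2_TL^2}+2\sup_I\Big|\int_IQ_\gamma\,dt\Big|+\int_0^T\big(|q_\gamma|+W_\gamma+Z_\gamma\big)dt.
\]
By \eqref{summable}, the first term sums to $O(\delta^{1/2})$ over all packets. The others sum to at most $C_\delta\rho^{1/8}$ over $\Gamma_N$. Gr\"onwall's lemma concludes the proof.
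\end{proof}

\section{Logarithmic estimate along light rays and exceptional sets}\label{sec:log}

\subsection{Averaged bound on the growth rates}

For a packet $\gamma$, let $\rho_\gamma$ be its width. Let $\kappa_\gamma\in\R^5$ be the vector of coefficients of the polynomials $z_\gamma(t)$ and $r_\gamma(t)^2$, whose degrees are at most one and two. We set
\[
L(\gamma,\gamma')\bydef\log\Big(2+\frac1{|\kappa_\gamma-\kappa_{\gamma'}|+\rho_\gamma+\rho_{\gamma'}}\Big).
\]
The following estimate replaces the $L^2_tL^\infty_x$ bound of the planar theory.

\begin{lemma}\label{lemma:rays}
For any finite family of packets in $\bigcup_N\Gamma_N$ and any weights $\mu_\gamma\ge0$,
\[
\sum_\gamma\mu_\gamma\int_0^Tb_\gamma\,dt\lesssim\log^{\frac12}\frac1\delta\;\Big(\sum_{\gamma,\gamma'}\mu_\gamma\mu_{\gamma'}L(\gamma,\gamma')\Big)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Fix $t$ and keep only the packets with $r_\gamma(t)\ge\delta$. Let $x_\gamma$ attain the supremum in \eqref{rate}, and let $\lambda_\gamma$ be the average over all rotations $R_\vartheta$ of the probability density $h^{-3}\varphi((\cdot-x_\gamma)/h)$, where $h=\rho_\gamma^{150}$. Since $|u|$ is rotation-invariant, $b_\gamma\le\int|u|\lambda_\gamma\,dx$. The duality between $\dot H^1$ and $\dot H^{-1}$ gives
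\begin{equation}\label{duality}
\sum_\gamma\mu_\gamma b_\gamma(t)\le\norm{\nabla u(t)}_{L^2}\Big(\sum_{\gamma,\gamma'}\mu_\gamma\mu_{\gamma'}U_{\gamma\gamma'}(t)\Big)^{\frac12},\qquad U_{\gamma\gamma'}\bydef\iint\frac{\lambda_\gamma(x)\lambda_{\gamma'}(x')}{4\pi|x-x'|}\,dxdx'.
\end{equation}

\subsubsection*{Mutual energy of two rings}
We have $|x-R_\vartheta x'|^2=d(x,x')^2+4r(x)r(x')\sin^2\frac{\vartheta-\vartheta_0}2$ for some $\vartheta_0$. Moreover, either $r(x')\ge r(x)/2$ or $d(x,x')\ge r(x)/2$. In both cases,
\begin{equation}\label{ring}
\int_0^{2\pi}\frac{d\vartheta}{|x-R_\vartheta x'|}\lesssim\frac1{r(x)}\log\Big(2+\frac{r(x)}{d(x,x')}\Big).
\end{equation}
Writing $d=d(\gamma(t),\gamma'(t))$, we claim that
\begin{equation}\label{mutual}
U_{\gamma\gamma'}\lesssim\frac1{r_\gamma}\min\Big\{\log\frac1{\rho_\gamma+\rho_{\gamma'}},\ \log\Big(2+\frac{r_\gamma}d\Big)\Big\}.
\end{equation}
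Note that $d(x,\gamma(t))\le3\rho_\gamma$ on the support of $\lambda_\gamma$. Thus, if $d\ge6(\rho_\gamma+\rho_{\gamma'})$, the claim follows from \eqref{ring}.

Otherwise, $r_\gamma$ and $r_{\gamma'}$ are comparable, so we may assume that $\rho_\gamma\ge\rho_{\gamma'}$. We insert $d(x,x')\ge|x_3-x_3'|$ in \eqref{ring}. Under $\lambda_\gamma$, the variable $x_3$ has a density $\lesssim1/h$. Hence
\[
U_{\gamma\gamma'}\lesssim\frac1{r_\gamma}\log\frac1h=\frac{150}{r_\gamma}\log\frac1{\rho_\gamma}.
\]
Since $r_\gamma/d\ge\delta/(12\rho_\gamma)\ge\rho_\gamma^{-1/2}/12$, this proves \eqref{mutual}.

\subsubsection*{Integration in time}
Let $I_\gamma\bydef\{t\in[0,T]:r_\gamma(t)\ge\delta\}$. By \eqref{duality} and the Cauchy--Schwarz inequality, it remains to bound the integral over $I_\gamma$ of the right-hand side of \eqref{mutual} by $C\log\frac1\delta\,L(\gamma,\gamma')$. From \eqref{crossing}, we have
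\begin{equation}\label{logdelta}
\int_{I_\gamma}\frac{dt}{r_\gamma}\lesssim\log\frac1\delta.
\end{equation}
This settles the case where $\ell\bydef|\kappa_\gamma-\kappa_{\gamma'}|\le\rho_\gamma+\rho_{\gamma'}$. In the other case, it suffices to show that
\begin{equation}\label{goal}
\int_{I_\gamma}\log\Big(2+\frac{r_\gamma}d\Big)\frac{dt}{r_\gamma}\lesssim\log\frac1\delta\,\log\Big(2+\frac1\ell\Big).
\end{equation}

By \eqref{logdelta}, we may restrict the integral to the times when $d\le r_\gamma$. At such times, the polynomials $p_1=z_\gamma-z_{\gamma'}$ and $p_2=r_\gamma^2-r_{\gamma'}^2$ satisfy $|p_k|\le3r_\gamma^{k-1}d$. For one value $k\in\{1,2\}$, the coefficients of $p_k$ have norm at least $\ell/2$. We factor this polynomial over $\mathbb C$, and use that $|t-w|\gtrsim(1+|w|)\min\{1,|t-\Re w|\}$ for $t\in[0,T]$ and $w\in\mathbb C$. This provides real numbers $t_i$ such that
\[
|p_k(t)|\gtrsim\ell\prod_{i=1}^k\min\{1,|t-t_i|\},\qquad\text{whence}\qquad\frac{r_\gamma}d\le\frac{3r_\gamma^k}{|p_k|}\lesssim\frac1\ell\prod_{i=1}^k\Big(1+\frac{r_\gamma}{|t-t_i|}\Big).
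\]
So \eqref{goal} follows from \eqref{logdelta} and the bound
\[
\int_{I_\gamma}\log\Big(1+\frac{r_\gamma}{|t-t_i|}\Big)\frac{dt}{r_\gamma}\lesssim\log\frac1\delta.
\]
To check the latter, use \eqref{logdelta} where $|t-t_i|\ge r_\gamma(t)/2$. Elsewhere, $r_\gamma(t)$ is comparable to $r_\gamma(t_i)$, because $r_\gamma$ is $1$-Lipschitz on $\R$, and the contribution is $O(1)$.
\end{proof}

\subsection{Capacity of the exceptional rays}

We call a packet $\gamma\in\Gamma_N$ \emph{bad} if
\[
\int_0^Tb_\gamma\,dt>\frac14\log\frac1\delta,
\]
and \emph{good} otherwise. Its trace is the compact set
\[
\Sigma_\gamma\bydef\big\{(t,r(x),z(x)):(t,x)\in K,\ |x-\gamma(t)|\le2\rho_\gamma\big\}\subset\R^3.
\]
We will use the classical dual characterization of Newtonian capacity \cite{Landkof}. For a nonempty compact set $\Sigma\subset\R^3$,
\begin{equation}\label{capacity}
\inf_\chi\norm{\nabla\chi}_{L^2(\R^3)}^2=\frac{4\pi}{\inf_\mu\mathcal J(\mu)},\qquad\mathcal J(\mu)\bydef\iint\frac{d\mu(X)d\mu(X')}{|X-X'|}.
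\end{equation}
Here $\chi\in C_c^\infty(\R^3;[0,1])$ equals $1$ on $\Sigma$, and $\mu$ is a probability measure on $\Sigma$.

\begin{proposition}\label{prop:capacity}
Given any finite family of bad packets, there is a function $\chi=\chi(t,r,z)$ in $C_c^\infty(\R^3;[0,1])$, equal to $1$ on their traces, such that
\begin{equation}\label{smallcap}
\norm{\nabla_{t,r,z}\chi}_{L^2(dt\,dr\,dz)}^2\lesssim\Big(\log\frac1\delta\Big)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mu$ be a probability measure on the union $\Sigma$ of the traces. Partition $\Sigma$ into Borel sets $\Sigma_\gamma'\subset\Sigma_\gamma$ and put $\mu_\gamma\bydef\mu(\Sigma_\gamma')$. Since the packets are bad, Lemma \ref{lemma:rays} gives
\[
\log\frac1\delta\lesssim\sum_{\gamma,\gamma'}\mu_\gamma\mu_{\gamma'}L(\gamma,\gamma').
\]
For a dyadic cube $\mathcal Q\subset\R^5$ of side $2^{-k}$, let $\Sigma_{\mathcal Q}$ be the union of the sets $\Sigma_\gamma'$ with $\kappa_\gamma\in\mathcal Q$ and $\rho_\gamma\le2^{-k}$. Up to a constant factor, $L(\gamma,\gamma')$ is at most one plus the number of integers $k\ge0$ with $|\kappa_\gamma-\kappa_{\gamma'}|+\rho_\gamma+\rho_{\gamma'}\le2^{-k}$. Each cube has boundedly many neighbors, so
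\[
\log\frac1\delta\lesssim1+\sum_{k\ge0}\ \sum_{\mathcal Q\text{ of side }2^{-k}}\mu(\Sigma_{\mathcal Q})^2.
\]

Fix $\mathcal Q$ and a packet $\gamma$ with $\kappa_\gamma\in\mathcal Q$. Every $(t,r,z)\in\Sigma_{\mathcal Q}$ satisfies
\[
|r^2-r_\gamma(t)^2|+|z-z_\gamma(t)|\lesssim2^{-k}.
\]
As $r$ is bounded below on $K$, the set $\Sigma_{\mathcal Q}$ lies within $C2^{-k}$ of the graph of the Lipschitz map $(r_\gamma,z_\gamma)$. It therefore meets $O(2^k)$ dyadic cubes $\mathcal O\subset\R^3$ of side $2^{-k}$. For a given $k$, the sets $\Sigma_{\mathcal Q}$ are disjoint, whence
\[
\sum_{\mathcal Q}\mu(\Sigma_{\mathcal Q})^2\lesssim2^k\sum_{\mathcal Q,\mathcal O}\mu(\Sigma_{\mathcal Q}\cap\mathcal O)^2\le2^k\sum_{\mathcal O}\mu(\mathcal O)^2\le2^k\iint_{|X-X'|\le2^{1-k}}d\mu\,d\mu.
\]
The sum over $k$ is $\lesssim\mathcal J(\mu)$. Also $1\lesssim\mathcal J(\mu)$, because $K$ is bounded. Thus $\mathcal J(\mu)\gtrsim\log\frac1\delta$ for every $\mu$, and we conclude with \eqref{capacity}.
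\end{proof}

\section{Weak stability and existence of global solutions}\label{sec:proof}

\subsection{High frequencies outside the exceptional set}

\begin{proposition}\label{prop:tail}
Assume that $(E,B)(0)$ belongs to a compact subset $\mathcal C$ of $L^2$. For every dyadic $N_0$ which is large enough in terms of $\delta$, $\mathcal C$, $\nu$, $\mathcal E$, $T$ and $K$, there is a function $\chi\in C_c^\infty(\R^3;[0,1])$, depending on the solution, which satisfies \eqref{smallcap} and
\[
\norm{(1-\chi)P_{\ge N_0}B}_{L^2(K)}\lesssim\delta^{\frac18}.
\]
\end{proposition}

\begin{proof}
By compactness of $\mathcal C$, the sum of $m_\gamma(0)$ over all packets with $N\ge N_0$ tends to zero uniformly as $N_0\to\infty$. Hence, for large $N_0$, Proposition \ref{prop:gronwall} gives
\begin{equation}\label{good}
\sum_{N\ge N_0}\ \sum_{\gamma\in\Gamma_N\text{ good}}m_\gamma^*\lesssim\delta^{-\frac14}\delta^{\frac12}=\delta^{\frac14}.
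\end{equation}
Choose a dyadic $N_1>N_0$, depending on the solution, with $\norm{P_{\ge N_1}B}_{L^2_TL^2}\le\delta$. Let $\chi$ be given by Proposition \ref{prop:capacity} for the finitely many bad packets with $N_0\le N<N_1$.

For each such $N$ and each $\xi$, let $\theta_\xi$ be the sum of $\phi_\gamma^2$ over the good packets $\gamma=(N,\xi,y)$. Then $0\le\theta_\xi\le1$ and $|\nabla\theta_\xi|\lesssim1/\rho$. On the set $K'\bydef K\cap\{\chi<1\}$, we have $\theta_\xi=1$, and therefore
\[
\sum_{N_0\le N<N_1}P_N\psi=\sum_{N,\xi}\Pi_\xi(\theta_\xi G_\xi)+\sum_{N,\xi}[\theta_\xi,\Pi_\xi]G_\xi\qquad\text{on }K'.
\]
The Fourier supports in the first sum on the right have bounded overlap. Since $\theta_\xi^2\le\theta_\xi$, its squared norm in $L^2(\R^3)$ is $\lesssim\delta^{1/4}$ at every time, by \eqref{good}. By \eqref{commutator}, the norm of the second sum is $\lesssim\sum_N\rho^{-6}(\rho\eta N)^{-1}\lesssim\delta$. We conclude by taking real parts.
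\end{proof}

\subsection{Proof of the main theorems}

Consider axisymmetric solutions $(u_n,E_n,B_n)$ of \eqref{approx}, with parameters $\epsilon_n\ge0$ tending to zero, which satisfy \eqref{energy} with a bounded right-hand side. Assume that $u_n(0)$ converges weakly and that $(E_n,B_n)(0)$ converges strongly in $L^2$. For Theorem \ref{thm:existence}, we take the solutions constructed in Section \ref{sec:scheme}. For Theorem \ref{thm:stability}, we take $\epsilon_n=0$.

\subsubsection*{Weak limits}
By \eqref{basic}, Maxwell's equations and the Aubin--Lions lemma, we can extract a subsequence such that $(u_n,E_n,B_n)(t)$ converges weakly in $L^2$ to $(u,E,B)(t)$, locally uniformly in $t$, and
\[
u_n\to u\ \text{ in }L^2_{\rm loc}(\R^+\times\R^3),\qquad(\nabla u_n,j_n)\rightharpoonup(\nabla u,j)\ \text{ in }L^2(\R^+\times\R^3).
\]
Then $u_n\times B_n\rightharpoonup u\times B$ in $L^2_TL^{3/2}$ and $e^{\epsilon_n\Delta}u_n\otimes u_n\to u\otimes u$ in $L^1_{\rm loc}$. So every term passes to the limit, except possibly the Lorentz force. In particular, $(E,B)$ is given by Duhamel's formula and is continuous in $L^2$. In the setting of Theorem \ref{thm:existence}, the limit satisfies \eqref{energy} by lower semicontinuity.

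\subsubsection*{The Lorentz force away from the axis}
Let $\Phi$ be a smooth axisymmetric field supported in a set $K$ as above. Given $\delta$, we apply Proposition \ref{prop:tail} to each solution, with a common $N_0$ so large that $\norm{P_{\ge N_0}B}_{L^2_TL^2}\le\delta$. This produces cutoffs $\chi_n$. Since $P_{<N_0}B_n\to P_{<N_0}B$ pointwise and boundedly,
\[
\limsup_{n\to\infty}\norm{(1-\chi_n)(B_n-B)}_{L^2(K)}\lesssim\delta^{\frac18}.
\]
We now write
\[
j_n\times(B_n-B)=\chi_n\,j_n\times B_n-\chi_n\,j_n\times B+(1-\chi_n)\,j_n\times(B_n-B),
\]
and apply Proposition \ref{prop:force} to the first term. We obtain
\[
\limsup_{n\to\infty}\Big|\iint\big(j_n\times(B_n-B)\big)\cdot\Phi\,dxdt\Big|\lesssim\norm\Phi_{C^1}\Big(\log^{-\frac12}\frac1\delta+\sup_n\norm{\chi_nB}_{L^2(K)}+\delta^{\frac18}\Big).
\]
By \eqref{smallcap} and Sobolev's inequality, $\sup_n\norm{\chi_n}_{L^6(K)}\to0$ as $\delta\to0$. Since $0\le\chi_n\le1$ and $B\in L^2(K)$, the whole right-hand side tends to zero. Finally, $j_n\times B\rightharpoonup j\times B$. We have proved that
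\begin{equation}\label{offaxis}
j_n\times B_n\to j\times B\quad\text{in}\quad\mathcal D'\big((0,\infty)\times\{r>0\}\big),
\end{equation}
because, all fields being axisymmetric, any test field can be replaced by its average over rotations.

\subsubsection*{Removal of the axis}
By \eqref{offaxis}, the identity
\begin{equation}\label{weak}
\iint\Big(-u\cdot\partial_t\Phi+(u\cdot\nabla u-j\times B)\cdot\Phi+\nu\nabla u:\nabla\Phi\Big)dxdt=0
\end{equation}
holds for all divergence-free fields $\Phi\in C_c^\infty((0,\infty)\times\R^3)$ which vanish near the axis. We now drop this last restriction. As before, we may assume that $\Phi$ is axisymmetric. The field
\[
A(t,x)\bydef\Big(\int_0^1\Phi_3(t,sx_1,sx_2,x_3)\,s\,ds\Big)\,e_z\times x
\]
is smooth and satisfies $|A|+|\partial_tA|\le Cr$. It has compact support, because $\Phi$ has no flux through horizontal planes. Moreover, $\nabla\times A=\Phi_re_r+\Phi_ze_z$. Hence
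\[
\Phi_\delta\bydef\zeta_\delta\Phi_\theta e_\theta+\nabla\times(\zeta_\delta A)=\zeta_\delta\Phi+\nabla\zeta_\delta\times A
\]
is divergence free and vanishes near the axis. It equals $\Phi$ for $r\ge\delta$, and
\[
|\Phi_\delta|+|\partial_t\Phi_\delta|+\delta|\nabla\Phi_\delta|\le C.
\]
Thus $\nabla\Phi_\delta$ is bounded in $L^2$ and converges weakly to $\nabla\Phi$ as $\delta\to0$. Since $u\cdot\nabla u$ and $j\times B$ are locally integrable, dominated convergence applies to the other terms, and \eqref{weak} holds for $\Phi$. So $(u,E,B)$ is a weak solution, and Theorem \ref{thm:existence} is proved.

\subsubsection*{Conclusion of the proof}
For Theorem \ref{thm:stability}, it remains to extend \eqref{offaxis} across the axis. Take any weak limit point, in the sense of measures, of $j_n\times B_n-j\times B$, and integrate it against a test function of time. The resulting measure on $\R^3$ is supported on the axis, by \eqref{offaxis}, and annihilates divergence-free test fields, by \eqref{weak}. It is therefore the gradient of a function of locally bounded variation. This function is constant on the connected set $\{r>0\}$, hence almost everywhere, and so the measure vanishes. \qed

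\appendix
\section{Dispersive estimates for axisymmetric fields}

Away from the axis, axisymmetric fields obey the planar Bernstein and Strichartz inequalities. We include a proof, which follows the usual duality method \cite{GV}. All constants here are absolute.

\begin{lemma}\label{lemma:strichartz}
Let $w\in L^2(\R^3)$ be a vector or tensor field whose Fourier transform is supported in $\{|\xi|\le2N\}$. If $|w|$ is rotation-invariant, then
\begin{equation}\label{bernstein}
\norm{\sqrt r\,w}_{L^\infty}\lesssim N\norm w_{L^2}.
\end{equation}
If $w$ is an axisymmetric vector field, then
\begin{equation}\label{strichartz}
\norm{\sqrt r\,e^{-it|D|}w}_{L^4(\R;L^\infty)}\lesssim N^{\frac34}\norm w_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling, we may take $N=1$. Then $|w(x)|^2\lesssim\int\langle R_\vartheta x-x'\rangle^{-4}|w(x')|^2dx'$ for every $\vartheta$. The average of the kernel in $\vartheta$ is $\lesssim1/r(x)$, which proves \eqref{bernstein}.

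By scaling and dyadic summation, it suffices to prove \eqref{strichartz} with $P_1w$ in place of $w$ on the left-hand side. The kernel of $e^{-it|D|}P_1^2$ satisfies the standard bound
\[
|k_t(x)|\lesssim\langle t\rangle^{-1}\big\langle|x|-|t|\big\rangle^{-4}.
\]
Write $r=r(x)$ and $r'=r(x')$, and let $s\ge1$. The condition $\big||x-R_\vartheta x'|-|t|\big|\le s$ confines $\cos(\vartheta-\vartheta_0)$, for some $\vartheta_0$, to an interval of length $\lesssim s^2\langle t\rangle/(rr')$. It therefore confines $\vartheta$ to a set of measure $\lesssim s\langle t\rangle^{1/2}(rr')^{-1/2}$. Summing over dyadic $s$, we get
\[
\int_0^{2\pi}|k_t(x-R_\vartheta x')|\,d\vartheta\lesssim\langle t\rangle^{-\frac12}(rr')^{-\frac12}.
\]
Hence, every axisymmetric field $H$ satisfies
\[
\norm{\sqrt r\,e^{-it|D|}P_1^2H}_{L^\infty}\lesssim|t|^{-\frac12}\norm{H/\sqrt r}_{L^1}.
\]
For a time-dependent axisymmetric field $H$, the Hardy--Littlewood--Sobolev inequality then gives
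\[
\Big\Vert\int_\R e^{it|D|}P_1H(t)\,dt\Big\Vert_{L^2}^2\lesssim\norm{H/\sqrt r}_{L^{4/3}(\R;L^1)}^2.
\]
This is the dual form of the desired estimate, since it is enough to test an axisymmetric field against axisymmetric fields.
\end{proof}

\end{document}
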